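# Generalized Hydrodynamics of the Hubbard Chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the generalized hydrodynamics of the one-dimensional Hubbard model from its unitary dynamics, at every nonzero coupling and for all macroscopic times. The initial states need only satisfy a law of large numbers for the conserved charges. This covers slowly varying local equilibria and the junction of two thermal states. We define the local densities of electrons, spin strings and $k$–$\Lambda$ strings through the time delays of impurities sent along the chain, and show that they always solve Takahashi's equations. A pair of impurities with conjugate spectral parameters measures a contracted configuration which, as for hard rods, evolves freely. The proof uses neither the Bethe ansatz nor a local equilibrium hypothesis.

*Keywords:* Hubbard model, generalized hydrodynamics, hydrodynamic limit

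*MSC 2020:* 82C10, 82C23, 82C22, 81R12

## 1 Introduction

The Hubbard chain consists of spin $\frac12$ fermions which hop on $\mathbb Z$ and interact when they share a site. We write its Hamiltonian as

$$H=\sum_x(h_x+uP_x),\quad h_x=i\sum_\sigma(c^*_{x+1,\sigma}c_{x\sigma}-c^*_{x\sigma}c_{x+1,\sigma}),\quad P_x=(1-2n_{x\uparrow})(1-2n_{x\downarrow}).\tag{1.1}$$

The substitution $c_x\to(-i)^xc_x$ gives the usual form, with $U=4u$. We take $u>0$. The attractive case follows by a particle–hole transformation.

The model is integrable [21, 23]. According to Takahashi's string hypothesis [25, 13], its quasiparticles are unbound electrons, strings of $n$ spin waves, and bound states of $n$ electron pairs, called $k$–$\Lambda$ strings. We label them by $0$, $n$ and $-n$. Following the scheme of generalized hydrodynamics (GHD) [5, 8], Ilievski and De Nardis [16] predicted that on the ballistic scale their densities obey

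$$\partial_t\rho_n(t,x,\lambda)+\partial_x\big(v^{\rm eff}_n(t,x,\lambda)\,\rho_n(t,x,\lambda)\big)=0,\qquad n\in\mathbb Z,\tag{1.2}$$

where $\lambda$ is the rapidity and $v^{\rm eff}$ depends on all the densities at $(t,x)$. We prove this prediction.

An equation of this type was first derived for hard rods by Boldrighini, Dobrushin and Sukhov [6]. Ferrari, Franceschini, Grevino and Spohn [14] gave a proof based on a height field, presenting the rods as a prototype for richer integrable models. Derivations also exist for the box-ball system, by Croydon and Sasada [10], and for the Toda lattice at small density, by Aggarwal and Nicoletti [1]. These systems are classical.

For quantum models, the predicted currents have been obtained in eigenstates and in generalized Gibbs ensembles [7, 26]. Passing from there to (1.2) requires local equilibrium, which is assumed. Doyon and Hübner [11] proposed a direct, nonrigorous derivation for the $\delta$-Bose gas. The Hubbard chain poses a further difficulty: the $\rho_n$ are defined by a conjecture on Bethe roots and have no evident meaning in an inhomogeneous state.

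Our proof follows the plan used for hard rods in [6, 14]: contract the configuration, let it move freely, and dilate it again. On the macroscopic level this plan was extended to other models in [12, 15]. The problem is to find an observable of the quantum chain that sees the contracted configuration. For this we send an impurity, called a *carrier*, from left to right. Its time delay is a conserved charge. Two carriers with complex conjugate parameters form a unitary system. Near a critical value of the parameters this system has two weakly coupled sectors, and the probability of leaving in one of them is a Laplace transform of the contracted density. The time evolution of this probability can be computed at the ends of the chain.

The word carrier comes from the box-ball system [24]. Our carriers are an explicit form of Shastry's Lax operator [23] and of its fused versions, which are associated with centrally extended $\mathfrak{su}(2|2)$ [3, 4]. A Yangian structure over the empty lattice appears in [22]. Reading string densities from fused charges is due, for the XXZ chain and under the string hypothesis, to Ilievski, Quinn, De Nardis and Brockmann [18], building on [17].

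We treat conserved quantities only, and do not prove that the local state approaches a generalized Gibbs ensemble. The formulas for the electron density and the magnetization require a sign condition on the initial state.

Section 2 states the results. Section 3 constructs the carriers, Section 4 proves the limit theorems, and Section 5 solves the macroscopic equation.

## 2 Summary of main results

**Takahashi's equations.** Species $n\ne0$ has rapidity $\lambda\in\mathbb R$. Species $0$ has rapidity $k\in\mathbb T=\mathbb R/2\pi\mathbb Z$, also written $\lambda$ when all species are treated together. Let $a_0=\delta$ and

$$a_n(\lambda)=\frac{nu}{\pi(\lambda^2+n^2u^2)},\qquad s(\lambda)=\frac1{4u\cosh(\pi\lambda/2u)}.$$

Then $\int s=\frac12$ and $s*(a_{n-1}+a_{n+1})=a_n$. For $f$ on $\mathbb T$, let $[f]$ be the density of the image of $f(k)dk$ under $k\mapsto\sin k$. Functions of the form $\cos k\,F(\sin k)$ have image zero.

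A family $(f_n,f^h_n)_{n\in\mathbb Z}$ of integrable functions with $\sup_n\|f_n^h\|_1<\infty$ solves *Takahashi's equations with source* $b\in L^1(\mathbb T)$ if

$$\begin{aligned}f_0+f_0^h&=b+\cos k\,\big(s*(a_1*[b]-f^h_1-f^h_{-1})\big)(\sin k),\\ f_{\pm n}+f^h_{\pm n}&=s*\big(f^h_{\pm(n-1)}+f^h_{\pm(n+1)}\big),\qquad n\ge1.\end{aligned}\tag{2.1}$$

Here $f^h_{+0}:=[f_0]$ and $f^h_{-0}:=[f_0^h]$. This is the decoupled form of the equations [25, 13]. The *empty solution* is $f=0$, $f_0^h=b$, $f^h_n=0$, $f^h_{-n}=a_n*[b]$. We denote its $f^h$ by $q$ when $b=1/2\pi$, and by $e$ when $b=\sin k/\pi$.

A *macrostate* $(\rho,\rho^h)$ is a nonnegative solution with source $q_0$, and $\rho^t:=\rho+\rho^h$. The numbers $\mathfrak m_{\pm n}:=\int\rho^h_{\pm n}$ are convex in $n$ and bounded, so they are nonincreasing and at most $1$. A *profile* is a measurable map from $\mathbb R$ to macrostates.

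**Conserved charges.** Let $z(w)$ be the root of $z+1/z=2w$ with $|z|<1$. For $n\in\mathbb Z$ and a spectral parameter $\mu$, define

$$\alpha=z\big(\mu-i(|n|+1)u\big)=re^{i\phi},\qquad\beta=z\big(\mu+i(|n|+1)u\big)=re^{-i\phi},\qquad r=\cos\theta.\tag{2.2}$$

For real $\mu$ we take $0<\phi<\pi$ and $0<\theta<\pi/2$. Elsewhere we continue analytically.

Let $\mathcal F$ be the Fock space of one site, and $M_n=\mathbb C^{n+1}$ the space of a spin $\vec S$ of size $n/2$. The space $C_n=\mathcal F\otimes M_{|n|}$ carries fermions $d_\sigma$, with parity $P_d$, and this spin. For $n\ge0$ put

$$K_n=\frac{2\vec S\cdot d^*\vec\sigma d+\frac12(1-P_d)}{n+1},\qquad K_{-n}=1-\tilde K_n,\tag{2.3}$$

where $\tilde K_n$ is obtained by exchanging $d_\uparrow$ and $d^*_\uparrow$. The two definitions agree at $n=0$. Let $\psi_n\in C_n$ be the empty state tensored with the highest weight vector. With $D_x=\sum_\sigma(c^*_{x\sigma}d_\sigma-d^*_\sigma c_{x\sigma})$ and $I=\{x,\dots,y\}$, define

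$$R_x=e^{i\phi K_n}e^{\theta D_x},\qquad U_I=R_y\cdots R_x,\qquad X_n^I(\mu)=\frac1{2\pi i}\langle\psi_n|U_I^{-1}\partial_\mu U_I|\psi_n\rangle.\tag{2.4}$$

The *charge* $X_n^I(\mu)$ acts on the sites of $I$ and is self-adjoint for real $\mu$. The energy is the first coefficient of $X_0$ at $\mu=\infty$.

The values $\xi_n[\rho]$ of the charges in a macrostate are given as follows. For $n\ge0$ put

$$\bar\xi_{\pm n}=s*(a_n*\rho^h_{\pm0}-\rho^h_{\pm n}),\qquad\varrho(k)=\rho_0(k)-\cos k\;\bar\xi_{-1}(\sin k).\tag{2.5}$$

Then, with $\operatorname{Im}k'>0$,

$$F(\sin k')\cos k'=\frac1{4\pi}\int\frac{e^{ik}+e^{ik'}}{e^{ik}-e^{ik'}}\varrho(k)\,dk,\qquad\xi_{\pm n}[\rho](\lambda)=2\operatorname{Re}F\big(\lambda-i(n+1)u\big)\pm\bar\xi_{\pm n}(\lambda).\tag{2.6}$$

**Laws of large numbers.** Let $(\omega_N)$ be a sequence of even states of the infinite chain. We write $O_N\to o$ *in* $\omega_N$ if $\omega_N(|O_N-o|^2)\to0$. For a bounded real interval $J$, the lattice sites in its dilation by $N$ are denoted $NJ$. The sequence *has profile* $\rho$ if

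$$N^{-1}X_n^{NJ}(\lambda)\to\int_J\xi_n[\rho(x)](\lambda)\,dx\quad\text{in }\omega_N,\qquad\text{for all }n,\ J\text{ and real }\lambda.$$

It is *locally ergodic* if, for almost every $x$, the state $\omega_N$ seen from the site $\lfloor Nx\rfloor$ converges weakly to a translation invariant ergodic state $\omega^x$.

**Theorem 2.1** (String–charge duality). *If every $N^{-1}X_n^{NJ}(\lambda)$ converges in $\omega_N$ to a constant, then $(\omega_N)$ has a profile, which is unique. In particular, every locally ergodic sequence has a profile.*

Given a profile $\rho(0)$, define the *heights* and the *contracted coordinates* by

$$\mathcal N_n(0,x,\lambda)=\int_0^x\rho_n(0,y,\lambda)\,dy,\qquad Z_n(0,x,\lambda)=\int_0^x\rho^t_n(0,y,\lambda)\,dy.$$

Since $0\le\rho\le\rho^t$, there are nondecreasing $1$-Lipschitz functions $\hat{\mathcal N}_n(\cdot,\lambda)$ with $\mathcal N_n=\hat{\mathcal N}_n(Z_n)$. We extend them by constants if necessary. By Lemma 5.1, for each $(t,x)$ there is a unique pair $\mathcal N(t,x),Z(t,x)$ such that

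$$\mathcal N_n=\hat{\mathcal N}_n(Z_n),\qquad(\mathcal N,Z-\mathcal N)\text{ solves (2.1) with source }xq_0-te_0.\tag{2.7}$$

Define $\rho(t)=\partial_x\mathcal N(t,\cdot)$ and $\rho^t(t)=\partial_xZ(t,\cdot)$. Let $\omega_N^t$ be the state $\omega_N$ evolved by (1.1) for the time $Nt$. Our main result is the following.

**Theorem 2.2** (Hydrodynamic limit). *If $(\omega_N)$ has profile $\rho(0)$, then $(\omega^t_N)$ has profile $\rho(t)$ for every $t\in\mathbb R$.*

Let $E_0=-2\cos k-2u$ and $E_{-n}=4\operatorname{Re}\sqrt{1-(\lambda+inu)^2}-4nu$. Call a state *phase invariant* if it is invariant under $c_{x\sigma}\to e^{i\gamma_\sigma}c_{x\sigma}$.

**Theorem 2.3** (Energy, density and magnetization). *In the setting of Theorem 2.2,*

$$\frac1N\sum_{x\in NJ}(h_x+uP_x)\to\int_J\Big(u+\sum_{n\ge0}\int E_{-n}\,\rho_{-n}(t,x)\Big)dx\quad\text{in }\omega_N^t.$$

*Suppose also that $(\omega_N)$ is locally ergodic, and that each $\omega^x$ is phase invariant, has at most one electron per site on average, and has nonnegative magnetization. Then*

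$$\frac1N\sum_{x\in NJ}(n_{x\uparrow}\pm n_{x\downarrow})\to\int_J\Big(\int\rho_0(t,x)\pm2\sum_{n\ge1}n\int\rho_{\mp n}(t,x)\Big)dx\quad\text{in }\omega_N^t.$$

These three theorems are proved in Section 4.

**Macroscopic evolution.** A *weak solution of GHD* consists of macrostates $\rho(t,x)$ and uniformly bounded functions $v^{\rm eff}_n(t,x,\lambda)$ with two properties:

- the currents $(v^{\rm eff}\rho,v^{\rm eff}\rho^h)$ solve (2.1) with source $e_0$ for almost every $(t,x)$;
- $\rho$ and $\rho^h$ are weakly continuous in $t$ and satisfy (1.2) in distributions.

The first property is the dressing equation that defines the effective velocity. The next two results are proved in Section 5.

**Theorem 2.4** (Cauchy problem). *For every profile $\rho(0)$, the family $\rho(t)$ is the unique weak solution of GHD with this initial value. Its velocities can be taken bounded by a constant $v_*$ depending only on $u$.*

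**Corollary 2.5** (Two reservoirs). *Let $\omega_N=\omega$ be a fixed state whose translates to the far left and far right converge to ergodic states, with fillings $\vartheta=\rho/\rho^t$ equal to $\vartheta^L$ and $\vartheta^R$. Then for $t>0$ the limit profile depends only on $x/t$, and almost everywhere*

$$\rho_n=\vartheta^L_n\rho_n^t\ \text{ where }v_n^{\rm eff}>x/t,\qquad\rho_n=\vartheta^R_n\rho_n^t\ \text{ where }v_n^{\rm eff}<x/t.$$

One-dimensional thermal states are unique and ergodic [2]. The corollary therefore applies to two half chains with arbitrary positive temperatures, chemical potentials and magnetic fields.

## 3 Carriers and time delays

Tensor products are graded, so even operators on different factors commute. We write $H_I$ for the Hamiltonian on $I$ with free ends, and $|0\rangle$ for an empty site.

**Carriers.** A *carrier* is a finite-dimensional Hilbert space $C$, graded by charge and by the $z$-component of spin, together with operators $R,V^{\rm in},V^{\rm out}$ on $C\otimes\mathcal F$. They conserve both gradings, $R$ is invertible, and Sutherland's relation holds:

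$$(H_I+V_y^{\rm out})\,U_I=U_I\,(H_I+V_x^{\rm in})\qquad\text{for all }I=\{x,\dots,y\}.\tag{3.1}$$

We count charge so that its minimum is zero, and call the subspace $M$ of charge zero the *ground space*. The carrier is *normalized* if $R=1$ and $V^{\rm in}=V^{\rm out}=0$ on $M\otimes|0\rangle$. A *submodule* is a graded subspace $C'$ with $R(C'\otimes\mathcal F)\subset C'\otimes\mathcal F$. A *homomorphism* is a graded map intertwining the operators $R$.

The product $C_a\otimes C_b$ is a carrier, with

$$R=R_aR_b,\qquad V^{\rm in}=V_b^{\rm in}+R_b^{-1}V_a^{\rm in}R_b,\qquad V^{\rm out}=V_a^{\rm out}+R_aV_b^{\rm out}R_a^{-1}.$$

The operator $R$ determines the $V$'s up to adding an endomorphism of $C$. Indeed, let $\delta^{\rm in},\delta^{\rm out}$ be the differences between two choices. On two sites, (3.1) gives $R_2^{-1}\delta_2^{\rm out}R_2=R_1\delta_1^{\rm in}R_1^{-1}$, so this operator acts on $C$ alone. On one site, (3.1) shows that it commutes with $R$.

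**Lemma 3.1.** *Formula (2.4) defines a normalized carrier $C_n(\mu)$, with $R(\mu)^*=R(\bar\mu)^{-1}$. On the vectors of maximal spin in $C_n\otimes\mathcal F$, $R$ acts as $e^{i\phi}$ and both $V$'s act as $i(\beta-\alpha)-2u$.*

*Proof.* Let $n\ge0$. Write $K=K_n$, $g=e^{i\phi K}$, $B=e^{\theta D}$, and set

$$V^0=2r\sin\phi\,K-2uK^2,\qquad V^{\rm out}=V^0-i\sin\theta\,D,\qquad V^{\rm in}=gV^{\rm out}g^{-1}.$$

From $B^{\mp1}cB^{\pm1}=rc\pm\sin\theta\,d$, and the same formula for $c^*$, we get

$$R_{x+1}^{-1}h_xR_{x+1}-R_xh_xR_x^{-1}=V_x^{\rm out}-V_{x+1}^{\rm in}.$$

By induction on $|I|$, this reduces (3.1) to one site.

The operator $K$ vanishes when $P_d=1$ and has eigenvalues $\pm1$ when $P_d=-1$. So $D$ changes $K$ by $\pm1$, and $g^{\pm1}Dg^{\mp1}=\cos\phi\,D\mp i\sin\phi\,[D,K]$. Decompose operators as $O=\sum_mO^{(m)}$ with $[D,O^{(m)}]=imO^{(m)}$. The one-site identity becomes

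$$\sin\tfrac{m\theta}2\,(V^0+uP)^{(m)}=m\sin\theta\sin\phi\cos\tfrac{m\theta}2\,K^{(m)}.$$

Here $V^0+uP=2r\sin\phi\,K+u(P_d+P)-u$. All terms are even and of degree at most four in the fermions, so only $m=\pm2,\pm4$ need checking. The rotation $e^{\pi D/2}$ exchanges $P$ and $P_d$. Hence

$$P^{(\pm2)}=-P_d^{(\pm2)},\qquad P^{(\pm4)}=P_d^{(\pm4)}=-2(n+1)K^{(\pm4)}.$$

The case $m=\pm2$ now holds identically. The case $m=\pm4$ reduces to

$$\sin^2\theta\,\sin\phi=2(n+1)u\,r,\tag{3.2}$$

which follows from (2.2). The other claims are immediate.

For negative indices we use the *particle–hole map* $c_\uparrow\leftrightarrow c_\uparrow^*$, $d_\uparrow\leftrightarrow d_\uparrow^*$. It fixes $h_x$ and $D$, reverses the sign of $u$, and exchanges minimal charge with maximal spin. Reversing $u$ in (2.2) reverses $\phi$. Thus $C_{-n}$ is the image of $C_n$ at coupling $-u$, with $R$ multiplied by $e^{i\phi}$. Adding $2r\sin\phi-2u$ to the images of the $V$'s normalizes it. ∎

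The algebra below holds for both signs of $u$, so the particle–hole map transfers results from $C_n$ to $C_{-n}$. Note also that $r=\sqrt{\alpha\beta}$ is two-valued. Changing its sign replaces $R$ by $PP_dRP_d$, which does not affect the charges. At $\mu$ and $\bar\mu$ we always take conjugate branches.

**Stable carriers.** A normalized carrier is *stable* if both $A_\pm=\langle0|R^{\pm1}|0\rangle$ have spectral radius less than one on $M^\perp$.

**Lemma 3.2.**

*(a) $C_n(\mu)$ is stable if $n\ge0$, or if $\mu$ is real. Products of stable carriers are stable.*

*(b) After a stable carrier crosses $\ell$ empty sites, its component outside $M$ is exponentially small in $\ell$.*

*(c) Every nonzero subquotient of a stable carrier has a nonzero part of charge zero.*

*Proof.* (a) Let $N_d$ be the number of $d$ fermions. Then $A_+=e^{i\phi K_n}r^{N_d}$ and $A_-=r^{N_d}e^{-i\phi K_n}$. For $n\ge0$, their eigenvalues on $M^\perp$ are among $\alpha,\beta,\alpha\beta$. For $n<0$ and real $\mu$ they are contractions and $A_-=A_+^*$. An eigenvector with unimodular eigenvalue has $N_d=0$. Since $\sin\phi\ne0$, it is also an eigenvector of $K_n$, so it is a multiple of $\psi_n$. For a product, $A_\pm$ is triangular with respect to the charge of one factor, and its diagonal part is the product of the two $A_\pm$.

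(b) The carrier can emit only a bounded number of electrons. Between emissions it evolves by $A_+$.

(c) On the lowest charge part of a subquotient, $A_+$ and $A_-$ induce mutually inverse maps. This is impossible if that charge is positive. ∎

By (c), a submodule of a stable carrier is determined by its ground part. In particular, a stable carrier with $\dim M=1$ is simple.

**Reduction to one electron.** Take a normalized carrier and two Fock basis states $\eta,\eta'$ with finitely many electrons. Let $\mathcal T(\eta',\eta)\in\operatorname{End}M$ be the compression of $\langle\eta'|U_I|\eta\rangle$ to $M$, for large $I$. Let $\tau_m\in\operatorname{End}(M\otimes\mathbb C^2)$ be this amplitude for a single electron moved $m$ sites to the right, and put $\tau(y)=\sum_m\tau_my^m$. For a product of carriers, $\tau=\tau_a\tau_b$.

**Proposition 3.3.** *Let $C,C'$ be normalized, and let a graded map $E:M\to M'$ satisfy $E\tau=\tau'E$.*

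*(a) If both carriers are stable, $E$ extends uniquely to a homomorphism. The extension is analytic in any parameters on which the data depend analytically.*

*(b) If $C'$ is stable and $E$ is onto, then $C'$ is a subquotient of $C$.*

*Proof.* We first show that $\Delta=E\mathcal T-\mathcal T'E$ vanishes, by induction on the number $j$ of electrons. Let $j\ge2$.

Let $x_i$ and $x_i'$ be the initial and final positions. The charge of the carrier on a bond equals the excess of $\eta$ over $\eta'$ to the left of that bond. These charges are nonnegative, and they sum to the displacement $m=\sum x_i'-\sum x_i$. If the set of all positions has a gap longer than $m$, the carrier crosses it in the ground space. Then $\mathcal T$ and $\mathcal T'$ factor into amplitudes with fewer electrons, and $\Delta$ vanishes. So the part $\Delta_m$ of displacement $m$ has finite support modulo translations.

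By (3.1), $\Delta$ commutes with $H$. Let $m$ be minimal with $\Delta_m\ne0$. The terms of displacement $m-1$ in $[\Delta,H]=0$ say that $\Delta_m$ commutes with the left hopping $\sum c^*_{x\sigma}c_{x+1,\sigma}$. The Fourier transform of the kernel of $\Delta_m$ is a Laurent polynomial on the torus $\prod y_i=\prod y_i'$, and its product with $\sum y_i-\sum y_i'$ is zero. For $j\ge2$ this last function is not identically zero. Hence $\Delta_m=0$, a contradiction.

The rest is the usual argument for minimal realizations. Let $\mathcal G\subset C\oplus C'$ be the submodule generated by the graph of $E$. Up to signs, words in the matrix elements of $R$ are matrix elements of some $U_I$. So $\Delta=0$ shows that the ground part of $\mathcal G$ is the graph of $E$. If $C'$ is stable, Lemma 3.2(c) gives $\mathcal G\cap C'=0$. Thus $\mathcal G$ is the graph of a homomorphism defined on a submodule containing $M$. By the same lemma, it is onto if $E$ is, and it is everywhere defined and unique if $C$ is stable. It is analytic because it is the unique solution of a linear system with analytic coefficients. ∎

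Let $n\ge0$. An electron meeting $C_n(\mu)$ stays in place with amplitude $r$, and moves $m\ge1$ sites with amplitude $-\sin^2\theta\,r^{m-1}g^m$. Checking the two eigenvalues of $K_n$ gives

$$\tau(y)=\frac{r-gy}{1-rgy}=\frac{-4iu\,ry}{(1-\alpha y)(1-\beta y)}\;L_n\Big(\frac{i}{2u}\Big(\frac{y+y^{-1}}2-\mu\Big)\Big),\tag{3.3}$$

where $L_n(w)=w+\frac12+\vec S\cdot\vec\sigma$ is the Lax operator of the Heisenberg chain. We use two classical facts about it [19, 9].

**(Y1)** There is a rational map $\check R_{nm}(w):M_n\otimes M_m\to M_m\otimes M_n$, regular and invertible for $|\operatorname{Re}w|<1$, such that $\check R_{nm}(w-w')$ intertwines $L_n(w)L_m(w')$ with $L_m(w')L_n(w)$. For $n=m$ it acts on total spin $j$ as $\prod_{l=j+1}^n\frac{l-w}{l+w}$.

**(Y2)** For $n\ge1$, the singlet line of $M_n\otimes M_n$ is invariant under $L_n(w+\frac12)L_n(w-\frac12)$, which acts on it as $L_0(w+\frac{n+1}2)L_0(w-\frac{n+1}2)$. The quotient is isomorphic to $L_{n+1}(w)L_{n-1}(w)$.

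**Conjugate pairs.** Let $\Omega_n=\{|\operatorname{Im}\mu|<u\}$ for $n\ne0$. Let $\Omega_0$ be the Riemann sphere without the two slits $[-1,1]\pm iu$. Near infinity, analyticity refers to the variable $1/\mu$. We write $\hat R,\hat U,\hat V$ for the operators of $C_n(\mu)\otimes C_n(\bar\mu)$.

Two unit vectors of this pair will be needed. The first is $\psi^\circ=\psi_n\otimes\psi_n$. The second, $\psi^\bullet$, is the singlet of the ground space if $n>0$, the particle–hole image of that singlet if $n<0$, and $\uparrow\otimes\uparrow$ if $n=0$.

**Lemma 3.4.** *For $\mu\in\Omega_n$ there is a real analytic, graded, positive definite $G(\mu)$ with $\hat R^*G\hat R=G$ and $G\hat V=\hat V^*G$. Both $\psi^\circ$ and $\psi^\bullet$ are eigenvectors of $G$.*

*Proof.* Let $n\ge0$. By (3.3) and Proposition 3.3, the positive matrix $\check R_{nn}(\operatorname{Im}\mu/u)$ extends to an isomorphism $G$ onto $C_n(\bar\mu)\otimes C_n(\mu)$. This says $G\hat R=\hat R^{*-1}G$, and uniqueness gives $G=G^*$. Let a vector cross many empty sites. Its $G$-norm is unchanged, and Lemma 3.2(b) shows that this norm is nonnegative. So $G>0$.

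The operators $G^{-1}\hat V^*G$ also satisfy (3.1). They differ from $\hat V$ by an endomorphism that vanishes on the ground space, and is therefore zero. The case $n<0$ follows by the particle–hole map. Each distinguished vector is an eigenvector either by (Y1) or because it spans a graded subspace. ∎

If $T^*T=G$, then $\mathsf U=T\hat UT^{-1}$ is unitary. Let $\zeta$ be a local holomorphic coordinate for $\mu$, and let a dot denote $\partial/\partial\operatorname{Re}\zeta$. The *time delay* of a family of carriers is $\mathcal X^I=\frac1{2\pi i}\mathsf U_I^{-1}\dot{\mathsf U}_I$.

Let $\psi\in\{\psi^\circ,\psi^\bullet\}$ be an eigenvector of $T$ and $T^*$. Define $X^I_{n,\psi}(\mu)$ by letting $\frac1{2\pi i}U_I^{-1}\partial_\mu U_I$ act on the second factor and taking its expectation in $\psi$. For $\psi^\circ$ this is $X_n^I(\mu)$. The basic identity is

$$Y^I:=2\operatorname{Re}\Big(\frac{d\mu}{d\zeta}X^I_{n,\psi}(\mu)\Big)=\langle\psi|\,\mathcal X^I+\mathsf U_I^*\Gamma\mathsf U_I-\Gamma\,|\psi\rangle,\qquad\Gamma=-2\operatorname{Re}\frac{(\partial_{\bar\zeta}T)T^{-1}}{2\pi i}.\tag{3.4}$$

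To prove it, compute twice the self-adjoint part of $\frac1{2\pi i}\mathsf U^*\partial_{\bar\zeta}\mathsf U$ in two ways. By unitarity it equals $\mathcal X^I$. On the other hand, $\partial_{\bar\zeta}$ acts only on $T$, on $T^{-1}$ and on the second carrier, which gives the remaining terms.

Take $T=G^{1/2}$ and use both coordinates $\zeta$ and $i\zeta$. We obtain $\|X^I_{n,\psi}(\mu)\|\le C|I|$, locally uniformly on $\Omega_n$ and uniformly as $\operatorname{Re}\mu\to\pm\infty$. We also obtain $\|X_0^I(\mu)\|\le C|I||\mu|^{-2}$ near infinity.

**Time delays are scalar.** Below, $O(1)$ means bounded in norm uniformly in $I$, and locally uniformly in $\lambda$. A smooth change of basis in a unitary carrier changes $\mathcal X^I$ by a conjugation and a term $O(1)$.

**Lemma 3.5.** *Let $\lambda$ be real. Up to $O(1)$, the time delays of*

$$C_n(\lambda),\qquad C_{n+1}(\lambda)\otimes C_{n-1}(\lambda)\ \ (n\ne0),\qquad C_0(\lambda+iy)\otimes C_0(\lambda-iy)\ \ (|y|>u),$$

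*with the factors in either order, act on the chain alone. They equal $X^I_n$, $X^I_{n+1}+X^I_{n-1}$ and $2\operatorname{Re}X_0^I(\lambda+iy)$, respectively. Each of these satisfies, for adjacent intervals,*

$$X^{I\cup I'}=X^I+X^{I'}+O(1).\tag{3.5}$$

*Proof.* Consider two unitary families and an analytic isomorphism $\check R:C(\lambda)\otimes C'(\lambda')\to C'(\lambda')\otimes C(\lambda)$. Differentiating the intertwining relation in $\lambda$ gives

$$U'^*\mathcal X_{(1)}U'=\check R^{-1}\mathcal X_{(2)}\check R+O(1).$$

Here $\mathcal X_{(j)}$ is the time delay of $C(\lambda)$ placed in the $j$th factor, and $U'$ acts on the second factor.

For the first and third families take $C'=C$. By (Y1) and Proposition 3.3, $\check R$ exists and equals $1$ at $\lambda'=\lambda$. So $\mathcal X_{(1)}$ is within $O(1)$ of $U'\mathcal X_{(2)}U'^*$, which commutes with every operator on the first factor. Averaging over a finite irreducible group of even and odd unitaries on that factor shows that $\mathcal X_{(1)}$ is within $O(1)$ of an observable of the chain. Its value is read from (2.4) or (3.4).

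The time delay of the second family is $\mathcal X'+U'^*\mathcal X_{(1)}U'$, and the same identity evaluates it. Finally, (3.5) follows from $\mathcal X^{I\cup I'}=\mathcal X^I+U_I^*\mathcal X^{I'}U_I$. ∎

**Detectors.** We now let $\mu$ approach the boundary of $\Omega_n$, with $\epsilon\downarrow0$ as in the following table. There $n\ge1$ and $z_n=z(\lambda+inu)$.

| Species | $\mu$ | $C^\circ$ | $C^\bullet$ | Phase | Energy |
|---|---|---|---|---|---|
| $n$ | $\lambda+i(u-\epsilon)$ | $C_{n+1}(\lambda)\otimes C_{n-1}(\lambda)$ | $C_0(\lambda+i(n+1)u)\otimes C_0(\lambda-i(n+1)u)$ | $1$ | $0$ |
| $-n$ | $\lambda-i(u-\epsilon)$ | $C_{-n-1}(\lambda)\otimes C_{-n+1}(\lambda)$ | the same, in reverse order | $\bar z_n/z_n$ | $E_{-n}$ |
| $0$ | $\sin(k-i\epsilon)-iu$ | $C_{-1}(\sin k)$ | $C_1(\sin k)$ | $-ie^{ik}$ | $E_0$ |

On $C^\bullet$, the operator $R$ is understood to be multiplied by the phase, and the energy is added to the $V$'s. We take $\zeta=\lambda-i\epsilon$, $-\lambda-i\epsilon$ and $k-i\epsilon$ in the three rows.

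For each species, the dot derivatives of the argument of the phase and of the energy are $2\pi q$ and $2\pi e$. In the second row this follows from $z(w)=w-i\sqrt{1-w^2}$ and Poisson's formula, which gives, with $w=\lambda+inu$,

$$q_{-n}=\frac1\pi\operatorname{Re}\frac1{\sqrt{1-w^2}},\qquad e_{-n}=\frac2\pi\operatorname{Re}\frac w{\sqrt{1-w^2}}.$$

**Proposition 3.6.** *Near any rapidity, including $\pm\infty$, one can choose*

$$T=(1-\Pi+\sqrt\epsilon\,\Pi)\,T_0.$$

*Here $T_0$ is analytic and invertible up to $\epsilon=0$, and $\Pi$ is a constant orthogonal projection with $\Pi\psi^\circ=0$ and $\Pi\psi^\bullet=\psi^\bullet$. Both are graded, and $\psi^\circ,\psi^\bullet$ are eigenvectors of $T$ and $T^*$.*

*The operators $\mathsf R=T\hat RT^{-1}$ and $\mathsf V=T\hat VT^{-1}$ are analytic in $(\lambda,\sqrt\epsilon)$. At $\epsilon=0$ they commute with $\Pi$, and the ranges of $1-\Pi$ and $\Pi$ are analytically isomorphic to $C^\circ$ and $C^\bullet$.*

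*Proof.* We first show that $G$ is analytic at $\epsilon=0$, that its kernel there is $C^\bullet$ with quotient $C^\circ$, and that $\partial_\epsilon G$ does not vanish as a form on the kernel.

*Species $n>0$.* The pair is still stable at $\epsilon=0$, so Proposition 3.3 makes $G$ analytic there. By (Y1), its kernel is the submodule whose ground part is the singlet, and the zero on the singlet is simple. The pair, $C^\circ$ and $C^\bullet$ all have the same four parameters $\alpha,\beta$, namely $z_n,z_{n+2}$ and their conjugates. Hence their scalar factors in (3.3) agree. Now (Y2) and Proposition 3.3 identify the kernel and the quotient.

*Species $-n$.* Apply the particle–hole map. The quotient contains $\psi^\circ$, because the image of the kernel does not reach charge zero.

*Species $0$.* Here $\beta=ie^{-ik-\epsilon}$, while $|\alpha|$ stays below one. On charge zero $G=1$. The identity $G=\langle0|\hat R^*G\hat R|0\rangle$ expresses $G-A_+^*GA_+$ on each charge sector through $G$ on lower sectors. On charges at least two, $A_+$ has spectral radius less than one up to $\epsilon=0$. So only charge one can obstruct analyticity.

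On charge one, for each spin direction, $A_+$ has eigenvalues $l_1=\bar\beta$ and $l_2=\alpha$. In the corresponding eigenbasis, $G_{ij}=\bar\gamma_i\gamma_j/(1-\bar l_il_j)$, where $\gamma_j$ is the amplitude for emitting the electron. In the first eigenvector, $C_0(\bar\mu)$ emits a wave proportional to $\bar\beta^x$, which then passes through $C_0(\mu)$. Therefore

$$\gamma_1=\overline{\sin\theta}\;\tau(1/\bar\beta)=\overline{\sin\theta}\;e^{i\phi}\,\frac{|\beta|^2-1}{\bar\beta-\alpha}.$$

So $G$ is analytic at $\epsilon=0$, and $G_{11}$ has a simple zero.

At $\epsilon=0$ the one-electron amplitude of the pair reduces to $\frac{|\alpha|}{\bar\alpha}\frac{\bar\alpha-y}{1-\alpha y}$. This is the amplitude of $C_{-1}(\sin k)$, on whose charge one sector $K_{-1}=1$. By Proposition 3.3(b), $C_{-1}(\sin k)$ is a subquotient of the pair. This argument does not depend on the sign of $u$ or on the order of the factors. By the particle–hole map, $C_1(\sin k)$ is also a subquotient, up to a phase. The two modules are simple, nonisomorphic and of dimension $8$, while the pair has dimension $16$. So they are its only composition factors. The kernel of $G$ is a nonzero submodule not containing $\psi^\circ$, so it is the second one. By Schur's lemma the isomorphisms span one-dimensional spaces, and can be chosen locally analytic.

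*Phases and energies.* The module $C^\bullet$ is simple, so its $V$'s are determined up to a scalar. In the first row both the pair and $C^\bullet$ are normalized on the singlet. In the other two rows, $\psi^\bullet$ has maximal spin both in the pair and in $C^\bullet$. The values in Lemma 3.1 multiply, for $R$, and add, for $V$, under products. Comparing them on $\psi^\bullet$ gives $\bar z_n/z_n$ and $-4\operatorname{Im}z_n$ in the second row. It gives $\bar\beta$ and $-2\operatorname{Im}\beta-2u$ in the third. These are the entries of the table.

*Choice of $T$.* On the kernel, $\partial_\epsilon G$ is a nonzero, nonnegative, invariant form. Since $C^\bullet$ is simple, it is positive definite. Let $\Pi'$ be the spectral projection of $G$ for its small eigenvalues. Locally there is an analytic graded unitary $\mathcal O$ which fixes $\psi^\circ,\psi^\bullet$ and conjugates $\Pi'$ to a constant $\Pi$. Then $T=\mathcal OG^{1/2}$ has the required form.

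The kernel is invariant under $\hat R$ and $\hat V$. So $(1-\Pi)T_0\hat RT_0^{-1}\Pi=O(\epsilon)$, and likewise for $\hat V$. Both off-diagonal blocks of $\mathsf R$ and $\mathsf V$ are therefore $\sqrt\epsilon$ times analytic functions. ∎

We call this unitary carrier the *detector* of the species. By Lemma 3.5, its time delay at $\epsilon=0$ is $X^{\circ,I}+\Pi Z^I+O(1)$, where

$$\begin{aligned}X^\circ_{\pm n}&=\pm\big(X_{\pm(n+1)}+X_{\pm(n-1)}\big)(\lambda),&X^\circ_{\pm n}+Z_{\pm n}&=|I|q_{\pm n}\pm2\operatorname{Re}X_0\big(\lambda+i(n+1)u\big),\\X_0^\circ&=\cos k\,X_{-1}(\sin k),&X_0^\circ+Z_0&=|I|q_0+\cos k\,X_1(\sin k).\end{aligned}\tag{3.6}$$

Define the *exit probability* $p^I=\langle\psi|\mathsf U_I^*\Pi\mathsf U_I|\psi\rangle$, an observable of the chain between $0$ and $1$. Put $p_{\rm in}=\langle\psi,\Pi\psi\rangle$. The form of $T$ gives $\Gamma=\Pi/4\pi\epsilon+O(\epsilon^{-1/2})$. So (3.4) becomes, uniformly in $I$,

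$$Y^I=\langle\psi|\mathcal X^I|\psi\rangle+\frac{p^I-p_{\rm in}}{4\pi\epsilon}+O(\epsilon^{-1/2}).\tag{3.7}$$

## 4 Limit theorems

**Macroscopic observables.** Let $\mathfrak B$ be the $C^*$-algebra of bounded sequences of even observables, modulo sequences tending to zero in norm. Let $\mathbf X_n^J(\lambda)$ be the class of $N^{-1}X_n^{NJ}(\lambda)$. Other bold letters are defined in the same way. Let $\mathfrak M$ be the unital $C^*$-algebra generated by the $\mathbf X^J_n(\lambda)$ with real $\lambda$.

By (3.5), these elements are additive in $J$ and are norm limits of spatial averages of local observables. Such averages commute in $\mathfrak B$. Hence $\mathfrak M$ is the algebra of continuous functions on a compact metric space $\mathcal P$. Along a subsequence, any sequence of states converges to a probability measure on $\mathcal P$. The law of large numbers means convergence to a point mass.

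By the bounds after (3.4), $\mathbf X^J_{n,\psi}(\mu)$ is a holomorphic $\mathfrak B$-valued function on $\Omega_n$. On the real axis it lies in $\mathfrak M$, is additive in $J$, and does not depend on $\psi$. These properties therefore hold on all of $\Omega_n$.

Next we take boundary values. The function $Y^{NJ}(\lambda,\epsilon)$ is harmonic, and by (3.7) it is $O(N)$ for $\epsilon\ge c/N$. Let $f$ be smooth, with compact support in a neighbourhood from Proposition 3.6. Then

$$\partial_\epsilon^2\int fY^{NJ}d\lambda=-\int f''Y^{NJ}d\lambda=O(N).$$

So $N^{-1}\int fY^{NJ}d\lambda$ is *Lipschitz in $\epsilon\ge c/N$*, uniformly in $N$ and in $J$ of bounded length. We may thus define

$$\mathbf N^J(f)=\lim_{\epsilon\to0}\int f\,\big(\mathbf Y^J(\lambda,\epsilon)-\mathbf X^{\circ,J}(\lambda)\big)\,d\lambda\in\mathfrak M.\tag{4.1}$$

The same element is obtained by taking $\epsilon=c/N$ in the defining sequence. It is additive in $J$, and $\|\mathbf N^J(f)\|\le C|J|\|f\|_1$.

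At a point of $\mathcal P$, the interval functions $\mathbf X_n$, $\mathbf N_n$, $\mathbf Z_n$ thus have bounded densities. We call them $\xi_n(x,\mu)$, $\rho_n(x,\lambda)$, $\rho^t_n(x,\lambda)$, and put $\rho^h=\rho^t-\rho$.

**The contracted configuration.** We omit the species index, fix $\kappa>0$, and set $\epsilon=\kappa/4\pi N$.

**Proposition 4.1.** *Let $J=(x_0,x_1]$. The sequence $\int fp^{NJ}d\lambda$ belongs to $\mathfrak M$. As a function on $\mathcal P$ it equals $\int fp\,d\lambda$, where, for $\psi=\psi^\circ$,*

$$p(\lambda)=\kappa\int_{x_0}^{x_1}\rho(x,\lambda)\exp\Big(-\kappa\int_x^{x_1}\rho^t(y,\lambda)\,dy\Big)dx.\tag{4.2}$$

*For $\psi=\psi^\bullet$, the same formula with $\rho^h$ in place of $\rho$ gives $1-p$.*

*Proof.* Write $I_x=N(x_0,x]$ and $p_x=p^{I_x}$. Cut $NJ$ into blocks $\mathcal B$ of length $\ell=\lfloor N^{1/4}\rfloor$. Setting $\epsilon=0$ on one block changes its time delay by $O(\ell^2\sqrt\epsilon)=O(1)$. So this delay is $X^{\circ,\mathcal B}+\Pi Z^{\mathcal B}+O(1)$. Observables of $\mathcal B$ commute with the passage through earlier blocks. Summing over blocks and using (3.5) and (3.7), we get, uniformly in $x$ and $\lambda$,

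$$\frac{p_x-p_{\rm in}}\kappa=\frac{Y^{I_x}-X^{\circ,I_x}}N-\frac1N\sum_{\mathcal B\subset I_x}p_{\mathcal B}Z^{\mathcal B}+o(1).\tag{4.3}$$

Here $p_{\mathcal B}$ is the value of $p$ at the entrance of $\mathcal B$.

By (3.7), $\|Y^{I_{x'}}-Y^{I_x}\|\le C(N|x'-x|+1/\epsilon')$ at any small fixed $\epsilon'$. Together with the Lipschitz property in $\epsilon$, (4.3) then gives

$$\Big\|\int f(p_{x'}-p_x)\,d\lambda\Big\|\le C\|f\|_1|x'-x|+o(1),$$

uniformly in $x,x'$. Since $\|p_x\|\le1$, this extends to integrable $f$.

Let $\mathbf p_x(f)\in\mathfrak B$ be the class of $\int fp_x$. Extend $\mathbf p_x$ to integrable $\mathfrak M$-valued functions by $\mathbf p_x(fO)=\mathbf p_x(f)O$, and extend $\mathbf N$ likewise. The functions $Z^{\mathcal B}/\ell$ are uniformly bounded and uniformly Lipschitz in $\lambda$. We may therefore freeze them on a fine partition of the rapidities and apply the last estimate on each piece. With $J'=(x,x']$, this gives

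$$\kappa^{-1}\big(\mathbf p_{x'}(f)-\mathbf p_x(f)\big)=\mathbf N^{J'}(f)-\mathbf p_x(f\mathbf Z^{J'})+O\big(\|f\|_1|J'|^2\big).$$

Put $f_x=f\exp(-\kappa\mathbf Z^{(x,x_1]})$. Then

$$\mathbf p_{x'}(f_{x'})-\mathbf p_x(f_x)=\kappa\,\mathbf N^{J'}(f_x)+O(|J'|^2).$$

Sum over a partition of $J$ and let its mesh tend to zero. This shows that $\mathbf p_{x_1}(f)\in\mathfrak M$, and that $p$ equals the right side of (4.2) plus $p_{\rm in}\exp(-\kappa\int_J\rho^t)$. Both claims follow. ∎

*Proof of Theorem 2.1.* We show that each point of $\mathcal P$ is a profile and that $\xi=\xi[\rho]$. Since $0\le p\le1$, dividing (4.2) by $\kappa$ and letting $\kappa\to0$ gives $\rho\ge0$ and $\rho^h\ge0$. The remaining relations are affine, so it suffices to prove them for averages over an interval.

The function $\xi_0$ is holomorphic off the two slits, real on the real axis, and $O(\mu^{-2})$ at infinity. Cauchy's formula gives

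$$\xi_0(\mu)=F(\mu-iu)+\overline{F(\bar\mu-iu)},$$

where $F$ is holomorphic off $[-1,1]$ and $\lim_{w\to\infty}wF(w)$ is purely imaginary. So $F(\sin k')\cos k'$ is holomorphic in the disk $|e^{ik'}|<1$ and real at its center. Its real part is bounded, because $\mathbf Y$ is. It is therefore the Herglotz integral (2.6) of a bounded function $\varrho$.

Put $\eta_n(\lambda)=2\operatorname{Re}F(\lambda-inu)$. Then $\xi_0=\eta_1$ on the real axis, and $\eta_{n+1}=a_1*\eta_n$ by Poisson's formula. Cauchy's formula for $F(w)-F(\bar w)$ gives $2\operatorname{Re}F(\lambda+inu)=\eta_n+a_n*[\varrho]$. Hence

$$2\operatorname{Re}\xi_0\big(\lambda+i(n+1)u\big)=a_n*[\varrho]+\eta_n+\eta_{n+2}.\tag{4.4}$$

Define $\bar\xi_{\pm n}=\pm(\xi_{\pm n}-\eta_{n+1})$. For species $0$, the boundary value of $\mathbf Y$ has density $\varrho+\cos k\,\eta_2(\sin k)$. So (3.6) and (4.1) give

$$\rho_0=\varrho+\cos k\,\bar\xi_{-1}(\sin k),\qquad\rho_0^t=q_0+\cos k\,(\bar\xi_1+\bar\xi_{-1})(\sin k).$$

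In particular $[\rho_0]=[\varrho]$ and $[\rho_0^t]=[q_0]$. It follows that $q_{\pm n}\pm a_n*[\varrho]=a_n*\rho^h_{\pm0}$. By (3.6) and (4.4),

$$\rho^t_{\pm n}=a_n*\rho^h_{\pm0}-\bar\xi_{\pm(n+1)}-\bar\xi_{\pm(n-1)},\qquad n\ge1.$$

For species $\pm n$, the density of $\mathbf Y$ is bounded and harmonic in the strip $\Omega_{\pm n}$, and even in $\operatorname{Im}\mu$. It equals $\pm2\xi_{\pm n}$ on the real axis. Its boundary value is $a_n*\rho^h_{\pm0}\pm(\eta_n+\eta_{n+2})-\rho^h_{\pm n}$. The Poisson kernel from the boundary to the axis is $2s$, so

$$\bar\xi_{\pm n}=s*(a_n*\rho^h_{\pm0}-\rho^h_{\pm n}).$$

These formulas give (2.1), (2.5) and (2.6).

It remains to bound the norms. The left side of (4.4) has integral zero, so

$$\mathfrak m_n=-2\int\xi_n\,d\lambda,\qquad\mathfrak m_{-n}=1+2\int\xi_{-n}\,d\lambda.\tag{4.5}$$

By (2.4), $|\xi_n|\le(|\phi'|+|\theta'|)/\pi$. The angle $\phi$ decreases from $\pi$ to $0$, and $\theta$ is monotone on each half line. So (4.5) is bounded uniformly in $n$.

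Formulas (2.5) and (2.6) can be inverted: $\xi_0$ determines $F$ and $\varrho$, and then $\xi$ determines $\bar\xi$ and $\rho$. This gives uniqueness.

Finally, by (3.5), $N^{-1}X_n^{NJ}$ is within $O(1/\ell)+o(1)$ of $\int_J\ell^{-1}X_n^{\lfloor Nx\rfloor+\{1,\dots,\ell\}}dx$. For a locally ergodic sequence, use the triangle inequality in $L^2(\omega_N)$, let $N\to\infty$, and apply the mean ergodic theorem as $\ell\to\infty$. The limit is a constant. ∎

**Free evolution.** We use the Lieb–Robinson bound [20]. There is a $v_{\rm LR}$ such that, for an even observable $O$ supported in an interval $I$, deleting bonds farther than $v_{\rm LR}|t|+l$ from $I$ changes $O(t)$ by at most $C|I|\|O\|e^{-l}$. The empty lattice is stationary. So a vector which is empty outside $N[-A,A]$ stays empty outside $N[-A',A']$ for times up to $N|t|$, with exponentially small error, whenever $A'>A+v_{\rm LR}|t|$.

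Let $I=N[-L,L]$. Let $\Phi_t,\Psi_t$ be bounded vectors evolving by $e^{-iNtH_I}$, possibly with an auxiliary tensor factor. Assume that throughout the time interval considered they are empty, with exponentially small error, on a positive fraction of $I$ at each end.

**Lemma 4.2.** *Take $\psi=\psi^\circ$. As $N\to\infty$, both*

$$N^{-1}\langle\Phi_t,X^I_n(\lambda)\Psi_t\rangle\qquad\text{and}\qquad\int f\exp(-\kappa te_n)\,\langle\Phi_t,p_n^I\Psi_t\rangle\,d\lambda$$

*differ from their values at $t=0$ by $o(1)$.*

*Proof.* Differentiating (3.1) in the rapidity gives, for any unitary family,

$$i[H_I+V^{\rm in},\mathcal X^I]=\frac1{2\pi}\big(\dot V^{\rm in}-U_I^*\dot V^{\rm out}U_I\big).$$

The self-adjoint operators $V^{\rm in}$ and $\dot V^{\rm in}$ annihilate $M\otimes|0\rangle$. So for a ground vector $\psi$,

$$\frac d{dt}\frac1N\langle\psi\otimes\Phi_t,\mathcal X^I\,\psi\otimes\Psi_t\rangle=-\frac1{2\pi}\big\langle U_I(\psi\otimes\Phi_t),\dot V^{\rm out}U_I(\psi\otimes\Psi_t)\big\rangle+o(1).\tag{4.6}$$

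Apply this first to $C_n(\lambda)$. By Lemma 3.2(b), the carrier and the last site end in $M\otimes|0\rangle$, up to $o(1)$. There $\dot V^{\rm out}=0$, which proves the first claim. By Vitali's theorem the claim extends to $\mu\in\Omega_n$. By the Lipschitz property it also holds for $N^{-1}\int fY^I$ at $\epsilon=\kappa/4\pi N$.

Now apply (4.6) to the detector. On the last $\ell$ sites, with $\ell$ fixed, we may put $\epsilon=0$. Both $C^\circ$ and $C^\bullet$ are stable up to a phase. So, as $\ell\to\infty$, the detector ends in the sum of their ground spaces, with the last site empty. This subspace does not depend on the rapidity, and on it $\dot{\mathsf V}^{\rm out}=2\pi e_n\Pi$. The right side of (4.6) is therefore $-e_n\pi_t+o(1)$, where $\pi_t=\langle\Phi_t,p_n^I\Psi_t\rangle$.

By (3.7),

$$\int f(\pi_t-\pi_0)\,d\lambda=\kappa\int_0^t\!\!\int fe_n\pi_{t'}\,d\lambda\,dt'+o(1).$$

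Since $\pi_t$ is bounded, iterating this identity proves the second claim. ∎

*Proof of Theorem 2.2.* Fix $t$ and an interval $J$, and take $A$ large. Replace $\omega_N$ by its restriction to $N[-A,A]$, with empty sites outside. By the Lieb–Robinson bound this does not affect the charges in $NJ$ at time $Nt$. By (5.1) below it does not affect $\rho(t)$ on $J$. We may also replace $H$ by $H_I$, with $L$ much larger than $A$. Purify the state to a vector $\Psi_0$.

Let $\nu$ be a limit law of $\Psi_t$ on $\mathcal P$. Its support consists of profiles that are empty outside $[-A',A']$. Let $O\in\mathfrak M$ be one of the observables of Lemma 4.2 at time $t$. By assumption and Proposition 4.1, its counterpart at time zero converges in $\Psi_0$ to a constant $o$.

Let $Q$ be a polynomial in the rescaled charges of subintervals of $[-A',A']$. Apply Lemma 4.2 to the solution with $\Phi_t=Q\Psi_t$. We get $\int\bar Q\,(O-o)\,d\nu=0$. These polynomials separate the points of the support of $\nu$, so $O=o$ on the support.

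Fix a profile $\tilde\rho$ in the support, and put

$$\tilde{\mathcal N}_n(x)=\int_{-L}^x\tilde\rho_n,\qquad\tilde Z_n(x)=\int_{-L}^x\tilde\rho_n^t-te_n.$$

Let $\mathcal N^0,Z^0$ be the corresponding functions at time zero. The total charges are conserved, so (3.6) gives $\tilde Z_n(L)=Z_n^0(L)-te_n$. By (4.2), the second conservation law now reads

$$\int e^{\kappa\tilde Z_n(x)}\,d\tilde{\mathcal N}_n(x)=\int e^{\kappa Z_n^0(x)}\,d\mathcal N_n^0(x),$$

for all $\kappa>0$ and almost every $\lambda$. So the image of $d\tilde{\mathcal N}_n$ under $\tilde Z_n$ equals the image of $d\mathcal N_n^0$ under $Z_n^0$. Since $0\le d\tilde{\mathcal N}_n\le d\tilde Z_n$, it follows that $\tilde{\mathcal N}_n$ is the same function of $\tilde Z_n$ as $\mathcal N_n^0$ is of $Z_n^0$.

Also $(\tilde{\mathcal N},\tilde Z-\tilde{\mathcal N})$ solves (2.1) with source $(x+L)q_0-te_0$. Subtracting $\mathcal N^0(0)$ and $Z^0(0)$ gives (2.7). By Lemma 5.1, $\tilde\rho=\rho(t)$. Thus $\nu$ is the point mass at $\rho(t)$. ∎

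**Energy, density and magnetization.** The charges do not record the direction of the magnetization, so its identification needs a separate argument. For a translation invariant state $\omega$, let $\mathfrak m_n(\omega)$ be the mean of $\mathfrak m_n$ in a limit law on $\mathcal P$. Put $m=\omega(n_{0\uparrow}-n_{0\downarrow})$.

**Lemma 4.3.** *We have $\mathfrak m_n(\omega)\ge m$ for all $n\ge1$. If $\omega$ is ergodic and phase invariant, then $\lim_n\mathfrak m_n(\omega)\le|m|$. The same holds for $\mathfrak m_{-n}$, with $m$ replaced by $\omega(1-n_{0\uparrow}-n_{0\downarrow})$.*

*Proof.* By the particle–hole map it suffices to treat positive indices. We have $R^{-1}\partial_\lambda R=i\phi'B^{-1}KB+\theta'D$, and $r=O(1/n)$ by (3.2). So (4.5) gives

$$\mathfrak m_n=\frac1\pi\int_0^\pi\bar K\,d\phi+O(1/n),$$

where $\bar K$ is the mean of $K$ along a long passage of the carrier. Up to $O(1/n)$, $B$ exchanges the fermions of the carrier and of the site. The vector $\hat S=2\vec S/n$ changes by $O(1/n)$ per site. So the mean of $K$ over a block of $\ell$ sites is $\hat S\cdot\vec m+O(\ell/n)$. Here $\hat S$ is taken at the entrance and $\vec m$ is the block average of $c_x^*\vec\sigma c_x$. Letting $n\to\infty$ and then $\ell\to\infty$, the ergodic theorem gives the upper bound.

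For the lower bound, assume $m>0$. Replace $\omega$ by the product of its restrictions to blocks of length $\ell$, each averaged over phases. By (3.5), this changes any fixed $\mathfrak m_n$ by $o(1)$ as $\ell\to\infty$. Since $\mathfrak m_n$ is nonincreasing, it suffices to show, for fixed $\ell$ and $\phi$, that the mean of $\hat S^z$ tends to $1$ as $n\to\infty$.

Let $j=S^z+n/2$ and $\varphi(j)=\log(j+j_0)$, with $j_0\ge2\ell$ to be chosen. Since $\|[K,\varphi]\|=O(n^{-1/2})$, setting $r=0$ changes the increment of $\varphi$ over a block by $O(n^{-3/2})$. With $r=0$, the spin interacts with the block through $\prod_xe^{i\phi K^x}$, where $K^x$ is $K$ with $c_x$ in place of $d$. By phase invariance, $j$ then performs a Markov step $\delta$ with $|\delta|\le\ell$. The off-diagonal elements of $K^x$ give $\mathbb E_j\delta^2\le C(j+1)/n$.

We claim that, with $c=4\ell m\sin^2\phi$ and uniformly in $j$,

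$$\mathbb E_j\delta\ge\frac{j+1}n\Big(c\Big(1-\frac jn\Big)-o(1)\Big).$$

Up to $O(1/n)$, each site spin is rotated by $2\phi$ about $\hat S$. This gives $\mathbb E_j\delta=c\frac jn(1-\frac jn)+O(1/n)$, which proves the claim when $j\to\infty$. For bounded $j$,

$$e^{i\phi K^x}=e^{-i\phi\sigma_x^z}+\frac{2i\sin\phi}n\big(S^+\sigma_x^-+S^-\sigma_x^+\big)+O(1/n).$$

Let $\Sigma^\pm=\sum_x\sigma_x^\pm$ on the block. First order perturbation theory gives

$$n\,\mathbb E_j\delta\to4\sin^2\phi\,\big((j+1)\,\omega(\Sigma^+\Sigma^-)-j\,\omega(\Sigma^-\Sigma^+)\big)\ge c(j+1),$$

because $\omega([\Sigma^+,\Sigma^-])=\ell m$. This proves the claim.

Use $\log(1+y)\ge y-y^2$ for $|y|\le\frac12$, and take $j_0\ge4C/c$. The expected increment of $\varphi$ is then at least $n^{-1}\big(c'(1-j/n)-o(1)\big)$, with $c'>0$. For fixed $n$ the function $\varphi$ is bounded, so its mean increment over many blocks tends to zero. Hence the mean of $1-j/n$ is $o(1)$. ∎

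*Proof of Theorem 2.3.* As $\mu\to\infty$, for $n=0$ we have $\theta=\frac\pi2-\frac1{2\mu}+O(\mu^{-2})$ and $\phi=\frac u\mu+O(\mu^{-2})$. At infinity the carrier brings $-c_{x-1}$ to the site $x$. This turns $D_x$ into $ih_{x-1}$ and $B^{-1}KB$ into $\frac12(1-P_x)$. Hence

$$\lim_{\mu\to\infty}4\pi\mu^2X_0^I(\mu)=H_I-u|I|+O(1).$$

On the macroscopic side, expanding (2.6) gives $\lim4\pi\mu^2\xi_0=\int E_0\varrho\,dk$. Convolving the equation for species $-n$ in (2.1) with $a_n$ and summing gives $\bar\xi_{-1}=\sum_{n\ge1}a_n*\rho_{-n}$. Since $2\int\cos^2k\;a_n(\lambda-\sin k)\,dk=E_{-n}(\lambda)$, the energy formula follows from Theorem 2.2.

For the magnetization, cut off the state as before, and add the spatial averages of $n_{x\sigma}$ to $\mathfrak M$. The algebra remains commutative. Averaging any sequence of states over the translations in $NJ$ gives translation invariant limit points. So Lemma 4.3 shows that, as elements of this algebra, the magnetization of $J$ is at most $\int_J\mathfrak m_n\,dx$ for every $n$.

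At time $t$, in any limit law, the magnetization of $J$ is therefore at most $\int_J\mathfrak m_\infty(t,x)\,dx$, where $\mathfrak m_\infty=\lim_n\mathfrak m_n$. For $J=[-L,L]$ both sides are conserved, and they agree at time zero by Lemma 4.3. By additivity, equality holds for every $J$. The same argument identifies one minus the electron density with $\mathfrak m_{-\infty}$. Finally, integrating (2.1) and summing by parts gives $\mathfrak m_{\pm\infty}=\mathfrak m_{\pm0}-2\sum_{n\ge1}n\int\rho_{\pm n}$. ∎

## 5 Macroscopic dynamics

**The fixed point problem.** The formulation (2.7) is that of Hübner and Doyon [15]. Here it can be solved with no smallness assumption.

**Lemma 5.1.** *Let the functions $\hat{\mathcal N}_n(\cdot,\lambda)$ be measurable in $\lambda$, nondecreasing, $1$-Lipschitz and zero at the origin. For each $b\in L^1(\mathbb T)$ there is a unique solution $(\mathcal N,Z-\mathcal N)$ of (2.1) with $\mathcal N_n=\hat{\mathcal N}_n(Z_n)$. It is Lipschitz in $b$ for the $L^1$ norms, uniformly in $n$.*

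*There is a $v_*$, depending only on $u$, such that adding $xq_0-te_0$ to the source, with $x\ge v_*|t|$, does not decrease any $Z_n$.*

*Proof.* Put $\mathcal H=Z-\mathcal N$. It is also a nondecreasing $1$-Lipschitz function of $Z$.

First consider the species $n\ge1$, with $\mathcal H_{+0}$ given. Their equations have the subsolution $-a_n*|\mathcal H_{+0}|$ and the supersolution $a_n*|\mathcal H_{+0}|$. Monotone iteration gives a solution between them. For two solutions, the $L^1$ distances $\delta_n$ between their $\mathcal H_n$ satisfy $2\delta_n\le\delta_{n-1}+\delta_{n+1}$. A bounded convex sequence is nonincreasing, so $\delta_n\le\delta_0$. In particular the solution is unique. If $\mathcal H_{+0}\ge0$, then $0\le\mathcal H_n\le a_n*\mathcal H_{+0}$. The same holds for the negative species.

Now take $\chi\in L^1[-1,1]$, and define

$$Z_0=b+\cos k\,\chi(\sin k),\qquad\mathcal H_{+0}=[\hat{\mathcal N}_0(Z_0)],\qquad\mathcal H_{-0}=[b]-\mathcal H_{+0}.$$

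Solve for the other species, and map $\chi$ to the restriction of $s*(a_1*[b]-\mathcal H_1-\mathcal H_{-1})$ to $[-1,1]$. Solutions of the lemma correspond to fixed points of this map. The two momenta with a given sine have opposite cosines. So a change of $\chi$ changes $\mathcal H_{\pm0}$ by at most the same amount, pointwise. The map is therefore a contraction with constant $2\int_{-1}^1s<1$. This gives existence, uniqueness and Lipschitz dependence.

The difference of two solutions solves a problem of the same kind, with translated functions $\hat{\mathcal N}_n$. So for the last claim it suffices to show that $Z\ge0$ when $b=xq_0-te_0$. Put $\chi_b=s*a_1*[b]$, and suppose that

$$b\ge0,\qquad b+\cos k\,\chi_b(\sin k)\ge0.$$

If $0\le\chi\le\chi_b$, then $Z_0\ge0$, and hence $0\le\mathcal H_{\pm1}\le a_1*\mathcal H_{\pm0}$. The contraction thus preserves the set $\{0\le\chi\le\chi_b\}$, and $Z\ge0$ at its fixed point.

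By continuity in $k$, it remains to check that both inequalities are strict for $b=q_0$. The second function is then the Lieb–Wu ground state density [21]. It is clearly positive for $\cos k\ge0$. For $\cos k<0$ it equals $\frac12|\cos k|\,\big((\delta-2s*a_1)*[q_0]\big)(\sin k)$. This convolution has Fourier multiplier $\tanh u|\omega|$. So it is minus the Hilbert transform, followed by convolution with $1/(2u\sinh(\pi\lambda/2u))$. Since $[q_0]=1/(\pi\sqrt{1-\lambda^2})$ on $(-1,1)$, the density equals

$$\frac{|\cos k|}{4\pi u}\int_{|y|>1}\frac{dy}{\sqrt{y^2-1}\,\sinh(\pi|y-\sin k|/2u)}>0.\qquad∎$$

In particular,

$$Z_n(0,x-v_*|t|)\le Z_n(t,x)\le Z_n(0,x+v_*|t|).\tag{5.1}$$

So the solution of (2.7) in the region $|x|+v_*|t|\le A$ depends only on the initial profile in $[-A,A]$.

**The Cauchy problem.**

*Proof of Theorem 2.4.* By Lemma 5.1 and (2.1), each $Z_n$ is continuous in $\lambda$ and Lipschitz in $(t,x)$, uniformly in $\lambda$. Monotonicity gives $|\partial_tZ_n|\le v_*\partial_xZ_n$. Put $v_n^{\rm eff}=-\partial_tZ_n/\partial_xZ_n$, with the value zero where the denominator vanishes.

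By the chain rule, $\nabla\mathcal N_n=\vartheta_n\nabla Z_n$ almost everywhere, with $0\le\vartheta_n\le1$. Hence

$$\partial_t\mathcal N=-v^{\rm eff}\rho,\qquad\partial_t(Z-\mathcal N)=-v^{\rm eff}\rho^h.$$

Differentiating the linear equations in (2.7) with respect to $x$ shows that $\rho$ is a macrostate. Differentiating with respect to $t$ gives the equation for the currents. Equality of the mixed derivatives gives (1.2).

Conversely, take any weak solution. Its conservation laws define Lipschitz heights $\mathcal N$ and $Z$, vanishing at the origin, with $x$-derivatives $\rho$ and $\rho^t$. They satisfy the linear equations in (2.7), as one sees by taking gradients.

Fix a species and a rapidity, and let $W=\mathcal N-\hat{\mathcal N}(Z)$. Then $W(0,\cdot)=0$ and $\partial_tW+v^{\rm eff}\partial_xW=0$ almost everywhere. Therefore

$$\partial_t(\rho^tW^2)+\partial_x(v^{\rm eff}\rho^tW^2)=0.$$

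Since $v^{\rm eff}$ is bounded, integration over trapezoids gives $\rho^tW^2=0$. Where $\rho^t=0$, the gradient of $W$ vanishes. So $\nabla(W^2)=0$ almost everywhere, and $W=0$. The heights thus solve (2.7), and Lemma 5.1 gives uniqueness. ∎

*Proof of Corollary 2.5.* The sequence is locally ergodic, with one macrostate on each half line. On the range of $Z_n(0,\cdot)$ we have $\hat{\mathcal N}_n(Z)=\vartheta_n^LZ$ for $Z<0$ and $\hat{\mathcal N}_n(Z)=\vartheta_n^RZ$ for $Z>0$. By uniqueness, the solution of (2.7) is positively homogeneous of degree one in $(t,x)$. Euler's identity gives $Z_n=\rho_n^t\,(x-tv_n^{\rm eff})$. So wherever $\rho_n^t>0$, the sign of $x/t-v_n^{\rm eff}$ selects the filling. ∎

## References

1. A. Aggarwal, M. Nicoletti, Hydrodynamic limit of the Toda lattice, arXiv:2611.23805.
2. H. Araki, Gibbs states of a one dimensional quantum lattice, *Commun. Math. Phys.* 14 (1969) 120.
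3. N. Beisert, The analytic Bethe ansatz for a chain with centrally extended su(2|2) symmetry, *J. Stat. Mech.* (2007) P01017.
4. N. Beisert, M. de Leeuw, P. Nag, Fusion for the one-dimensional Hubbard model, *J. Phys. A* 48 (2015) 324002.
5. B. Bertini, M. Collura, J. De Nardis, M. Fagotti, Transport in out-of-equilibrium XXZ chains: exact profiles of charges and currents, *Phys. Rev. Lett.* 117 (2016) 207201.
6. C. Boldrighini, R. L. Dobrushin, Yu. M. Sukhov, One-dimensional hard rod caricature of hydrodynamics, *J. Stat. Phys.* 31 (1983) 577.
7. M. Borsi, B. Pozsgay, L. Pristyák, Current operators in Bethe ansatz and generalized hydrodynamics, *Phys. Rev. X* 10 (2020) 011054.
8. O. Castro-Alvaredo, B. Doyon, T. Yoshimura, Emergent hydrodynamics in integrable quantum systems out of equilibrium, *Phys. Rev. X* 6 (2016) 041065.
9. V. Chari, A. Pressley, Yangians and R-matrices, *Enseign. Math.* 36 (1990) 267.
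10. D. Croydon, M. Sasada, Generalized hydrodynamic limit for the box-ball system, *Commun. Math. Phys.* 383 (2021) 427.
11. B. Doyon, F. Hübner, Towards an ab initio derivation of generalised hydrodynamics from a gas of interacting wave packets, arXiv:2307.09307.
12. B. Doyon, H. Spohn, T. Yoshimura, A geometric viewpoint on generalized hydrodynamics, *Nucl. Phys. B* 926 (2018) 570.
13. F. Essler, H. Frahm, F. Göhmann, A. Klümper, V. Korepin, *The One-Dimensional Hubbard Model*, Cambridge University Press, 2005.
14. P. A. Ferrari, C. Franceschini, D. G. E. Grevino, H. Spohn, Hard rod hydrodynamics and the Lévy Chentsov field, arXiv:2211.11117.
15. F. Hübner, B. Doyon, Existence and uniqueness of solutions to the generalized hydrodynamics equation, arXiv:2411.04922.
16. E. Ilievski, J. De Nardis, Ballistic transport in the one-dimensional Hubbard model: the hydrodynamic approach, *Phys. Rev. B* 96 (2017) 081118(R).
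17. E. Ilievski, M. Medenjak, T. Prosen, Quasilocal conserved operators in the isotropic Heisenberg spin-1/2 chain, *Phys. Rev. Lett.* 115 (2015) 120601.
18. E. Ilievski, E. Quinn, J. De Nardis, M. Brockmann, String-charge duality in integrable lattice models, *J. Stat. Mech.* (2016) 063101.
19. P. Kulish, N. Reshetikhin, E. Sklyanin, Yang–Baxter equation and representation theory I, *Lett. Math. Phys.* 5 (1981) 393.
20. E. H. Lieb, D. W. Robinson, The finite group velocity of quantum spin systems, *Commun. Math. Phys.* 28 (1972) 251. For fermions: B. Nachtergaele, R. Sims, A. Young, *Contemp. Math.* 717 (2018) 93.
21. E. H. Lieb, F. Y. Wu, Absence of Mott transition in an exact solution of the short-range, one-band model in one dimension, *Phys. Rev. Lett.* 20 (1968) 1445.
22. S. Murakami, F. Göhmann, Yangian symmetry and quantum inverse scattering method for the one-dimensional Hubbard model, *Phys. Lett. A* 227 (1997) 216.
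23. B. S. Shastry, Decorated star-triangle relations and exact integrability of the one-dimensional Hubbard model, *J. Stat. Phys.* 50 (1988) 57.
24. D. Takahashi, J. Matsukidaira, Box and ball system with a carrier and ultradiscrete modified KdV equation, *J. Phys. A* 30 (1997) L733.
25. M. Takahashi, One-dimensional Hubbard model at finite temperature, *Prog. Theor. Phys.* 47 (1972) 69.
26. T. Yoshimura, H. Spohn, Collision rate ansatz for quantum integrable systems, *SciPost Phys.* 9 (2020) 040.
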